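# Hyperdescent for the algebraic K-theory of the K(n)-local sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every height $n\ge1$ we prove
$$L_{K(n+1)}\mathrm K(\mathbb S_{K(n)})\simeq\big(L_{K(n+1)}\mathrm K(E_n)\big)^{h\mathbb G_n},$$
with a descent spectral sequence that has a horizontal vanishing line. The telescopic version of this statement is known to be false. We show that the telescopic comparison map is exactly $K(n+1)$-localization. We also prove that the left side has finite homotopy groups modulo any finite complex of type $n+1$, and that $L_{K(n+1)}\mathrm K(R)$ depends only on $L_{K(n)\oplus K(n+1)}R$.

## 1. Introduction

Fix a prime $p$ and an integer $n\ge1$. Write
$$\mathbf K=L_{K(n+1)}\mathrm K,\qquad \mathbf K^f=L_{T(n+1)}\mathrm K .$$
"Ring" means $\mathbb E_1$-ring spectrum, and "commutative ring" means $\mathbb E_\infty$-ring spectrum. Let $E_n$ and $\bar E$ be the height $n$ Lubin–Tate theories over $\mathbb F_{p^n}$ and $\overline{\mathbb F}_p$, with extended Morava stabilizer groups $\mathbb G_n$ and $\bar{\mathbb G}$. Throughout, $V$ is a finite $p$-local spectrum of type $n+1$, and $\hat\otimes$ is the $K(n)$-local tensor product.

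### 1.1 The problem and earlier work

Thomason's theorem [Th85] computes the $K(1)$-local K-theory of a field from that of its separable closure, by Galois cohomology. Ausoni and Rognes [AR02, AR08] proposed to do the same at every height. The central example is the profinite Galois extension $\mathbb S_{K(n)}\to E_n$. The following was known.

* Clausen and Mathew [CM] proved étale hyperdescent for telescopically localized K-theory, under finiteness hypotheses. They also gave a nilpotence criterion for hyperdescent. Their theorem does not apply to $\mathbb S_{K(n)}\to E_n$, which is not pro-étale.
* Clausen, Mathew, Naumann and Noel proved descent for finite Galois extensions under a hypothesis on $\mathrm K_0$ [CMNN1], and for all finite $p$-groups [CMNN2]. Burklund and Clausen have announced the case of all finite groups; see [Jin, Remark 3.30]. Finite descent does not imply descent for a profinite group.
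* Ben-Moshe, Carmeli, Schlank and Yanovski [BCSY] proved hyperdescent for $\mathbf K$ along the cyclotomic tower. This tower corresponds to the quotient $\mathbb Z_p^\times$ of $\mathbb G_n$, which is the whole group only for $n=1$. The hyperdescent question for $\mathbb G_n$ is raised in [CMNN2, Example 4.17] and [BCSY, §1.1].
* Burklund, Hahn, Levy and Schlank [BHLS] showed that cyclotomic hyperdescent fails for $\mathbf K^f$, and so disproved the telescope conjecture. They also showed that hyperdescent fails for $\mathbf K$ along some other profinite Galois extensions.

### 1.2 Results

Let $G$ be a profinite group. A *$G$-Galois tower* $A\to B$ is a sheaf $G/U\mapsto B_U$ of $K(n)$-local commutative rings on finite continuous $G$-sets, such that $B_U\to B_N$ is a $K(n)$-local $U/N$-Galois extension [Ro] for all open subgroups $N\trianglelefteq U$. Here $A=B_G$ and $B=L_{K(n)}\operatorname{colim}B_U$.

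Call the tower *potentially tame* if for all such $N\trianglelefteq U$ there is an element
$$x\in\pi_0(\bar E\hat\otimes B_N)\quad\text{with}\quad \sum_{g\in U/N}gx=1 .$$

The towers $\mathbb S_{K(n)}\to E_n$ and $\mathbb S_{K(n)}\to\bar E$ are potentially tame. Indeed, $\pi_0(\bar E\hat\otimes B_N)$ is the ring of functions $G/N\to\pi_0\bar E$ ([DH], [Ro, §5.4]), and $U/N$ acts freely on $G/N$. Towers of finite étale Galois extensions are also potentially tame, since their trace maps are surjective on $\pi_0$.

Let $\mathcal F$ be a sheaf of $T(n+1)$-local spectra on finite continuous $G$-sets. Extend it to profinite $G$-sets by $\mathcal F(\lim S_i)=L_{T(n+1)}\operatorname{colim}\mathcal F(S_i)$. Its *stalk* is $\mathcal F(G)$. The continuous homotopy fixed points of the stalk are
$$\mathcal F(G)^{hG}=\operatorname{Tot}\mathcal F(G^{\bullet+1}).$$

**Theorem A (hyperdescent).** *There is an integer $d=d(n,p)$ with the following property. Let $A\to B$ be a potentially tame $G$-Galois tower and $R$ a $K(n)$-local $\mathbb E_1$-$A$-algebra. Then $G/U\mapsto\mathbf K(R\hat\otimes_AB_U)$ is a Postnikov complete, hence hypercomplete, sheaf with stalk $\mathbf K(R\hat\otimes_AB)$, and*
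$$\mathbf K(R)\xrightarrow{\ \sim\ }\mathbf K(R\hat\otimes_AB)^{hG}.$$
*There is a strongly convergent spectral sequence*
$$E_2^{s,t}=H^s_c\big(G;\pi_t(V\otimes\mathbf K(R\hat\otimes_AB))\big)\Rightarrow\pi_{t-s}(V\otimes\mathbf K(R))$$
*with $E_{d+2}^{s,t}=0$ for $s>d$. In particular, $\mathbf K(\mathbb S_{K(n)})\simeq\mathbf K(E_n)^{h\mathbb G_n}$.*

No finiteness hypothesis is made on $G$, $A$ or $R$. By [BHLS], some hypothesis on the tower is necessary.

**Theorem B (the telescopic comparison map).**

1. *For every $K(n)$-local ring $R$, the map $\mathbf K^f(R)\to\mathbf K^f(R\hat\otimes E_n)^{h\mathbb G_n}$ is $K(n+1)$-localization.*
2. *If $R$ is an $\mathbb E_1$-algebra over a complex orientable $K(n)$-local commutative ring, then $\mathbf K^f(R)\simeq\mathbf K(R)$.*

So the failure of the telescope conjecture is the only obstruction to descent along $\mathbb S_{K(n)}\to E_n$.

**Theorem C (purity for Morava K-theory).** *A map of rings that is a $K(n)\oplus K(n+1)$-equivalence induces an equivalence on $\mathbf K$.*

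This is the Morava K-theory analogue of the telescopic purity theorem of [LMMT].

**Theorem D (finiteness).** *For every open subgroup $U\subset\mathbb G_n$ and every $t$, the group $\pi_t(V\otimes\mathbf K(E_n^{hU}))$ is finite. In particular this holds for $\mathbb S_{K(n)}$.*

The telescopic analogue of Theorem D is false, by the computations of [BHLS] at $n=1$.

We also need finite Galois descent.

**Theorem E.** *Let $G$ be a finite group, $A\to B$ a $T(n)$-local $G$-Galois extension, and $R$ a $T(n)$-local $\mathbb E_1$-$A$-algebra. Then $\mathbf K^f(R)\simeq\mathbf K^f(L_{T(n)}(R\otimes_AB))^{hG}$, and likewise for $\mathbf K$.*

Theorem E is the finite-group form of the Ausoni–Rognes conjecture for $n\geq 1$, announced by Burklund and Clausen. We claim no priority for it. We prove it because we know of no written proof. To our knowledge Theorems A–D are new, apart from the étale and cyclotomic cases above and special cases that follow from known computations. Theorems B and D use the preprints [AK] and [ABM]; Theorems A, C and E do not.

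The main observation is that the $S^1$-equivariant augmentation $\mathrm{THH}(MU)\to MU$ forces $\mathbf K$ to satisfy descent along $\mathbb S\to MU$ with a uniform bound. After this base change, a potentially tame tower acquires elements of trace one. These give the uniform nilpotence that the Clausen–Mathew criterion requires.

## 2. Preliminaries

### 2.1 Quoted results

$\mathrm{TC}$ always denotes $p$-complete topological cyclic homology.

**(Q1) Purity** [LMMT, CMNN2]. A map of rings that is a $T(n)\oplus T(n+1)$-equivalence induces an equivalence on $\mathbf K^f$, hence on $\mathbf K$. This applies to $\tau_{\ge0}R\to R$. For connective $R$, the cyclotomic trace gives $\mathbf K^f(R)\simeq L_{T(n+1)}\mathrm{TC}(R)$.

**(Q2)** For a connective cyclotomic spectrum $X$ there is a natural fiber sequence [NS]
$$\mathrm{TC}(X)\to (X^\wedge_p)^{hS^1}\to (X^{tC_p})^{h(S^1/C_p)}.$$
The last two terms depend only on the underlying spectrum with $S^1$-action. The functor $\mathrm{TC}/p$ preserves colimits of connective cyclotomic spectra [CMM, Theorem 2.7].

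**(Q3) Chromatic facts.** Let $i\ge1$.

* (a) $L_i$ is smashing, and $L_i\mathbb S$ lies in the thick tensor ideal generated by $MU$ (Hopkins–Ravenel [Ra, Ch. 8]). Hence $L_{T(i)}=L_{K(i)}$ on modules over an $L_i$-local ring.
* (b) $T(i)\otimes MU$ and $K(i)$ have the same acyclics, and $L_{T(i)}=L_{K(i)}$ on $MU$-modules [Ho, §1].
* (c) For finite groups, the norm map from homotopy orbits to homotopy fixed points is an equivalence in $\mathrm{Sp}_{T(i)}$ and in $\mathrm{Sp}_{K(i)}$ [Ku].
* (d) $T(i)$-local spectra are $T(i+1)$-acyclic. Tensoring with a finite spectrum of type $i$ is a conservative functor $\mathrm{Sp}_{T(i)}\to\mathrm{Sp}$ that preserves limits and colimits.

By (a), a $K(n)$-local Galois extension is also a $T(n)$-local one.

**(Q4)** ([CMNN2], Theorem C, and the extension of Theorem B there to arbitrary finite groups.) Let $\mathcal D$ be a small idempotent-complete stable $\infty$-category.

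* (a) If its mapping spectra are $L^f_{n-1}$-local, then $\mathbf K^f(\mathcal D)=0$.
* (b) If they are $L_n^f$-local and a finite group $G$ acts on $\mathcal D$, then $\mathbf K^f(\mathcal D^{hG})\simeq\lim_{G/H}\mathbf K^f(\mathcal D^{hH})$. The limit is over the orbits $G/H$ with $H$ cyclic of order prime to $p$.

### 2.2 Exponents and nilpotence

Let $X^{-1}\to X^\bullet$ be an augmented cosimplicial object in a stable $\infty$-category. Put
$$F_k=\operatorname{fib}(X^{-1}\to\operatorname{Tot}_kX^\bullet),\qquad F_{-1}=X^{-1}.$$
We say it has *exponent $\le m$* if $F_{k+m}\to F_k$ is null for all $k\ge-1$.

**Lemma 2.1.**

1. *Having exponent $\le m$ is preserved by exact functors and retracts. Exponents are subadditive in fiber sequences.*
2. *A split augmented cosimplicial object has exponent $\le1$.*
3. *If the exponent is $\le m$, then $X^{-1}\simeq\operatorname{Tot}X^\bullet$, and $X^{-1}$ is a retract of $\operatorname{Tot}_{m-1}X^\bullet$.*

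*Proof.* (1) Only subadditivity needs comment. Let $F'\to F\to F''$ be a fiber sequence of towers whose outer terms have exponents $a$ and $b$. Then $F_{k+a+b}\to F_{k+a}$ lifts to $F'_{k+a}$, so its composite to $F_k$ is null.

(2) Apply $\operatorname{map}(Z,-)$ for any object $Z$. The resulting augmented cosimplicial spectrum has exact complexes of homotopy groups. Its maps $F_{k+1}\to F_k$ are therefore zero on homotopy groups. Now take $Z=F_{k+1}$.

(3) The tower $F_k$ is pro-zero, and $F_{m-1}\to F_{-1}=X^{-1}$ is null. ∎

Following [CM, Definition 4.18], a spectrum with an action of a finite group $G$ is *$d$-nilpotent* if it is a retract of an iterated extension of $d+1$ induced objects. We use these standard properties.

* Exact functors preserve $d$-nilpotence.
* An extension of an $a$-nilpotent object by a $b$-nilpotent object is $(a+b+1)$-nilpotent.
* A product of $0$-nilpotent objects is $0$-nilpotent, since induction agrees with coinduction.
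* A module over a $d$-nilpotent algebra is $d$-nilpotent [CM, Lemma 4.19].

If $X$ is $d$-nilpotent, its cobar complex $X^{hG}\to\prod_{G^\bullet}X$ has exponent $\le d+1$. This follows from Lemma 2.1, because the cobar complex of an induced object is split.

## 3. Descent along $\mathbb S\to MU$

Dundas and Rognes [DR] proved descent along $\mathbb S\to MU$ for unlocalized K-theory and TC, using connectivity estimates. Those estimates say nothing after chromatic localization. We need the following uniform statement.

**Proposition 3.1.** *There is an integer $m=m(n,p)$ such that, for every small diagram of rings $R\colon I\to\operatorname{Alg}(\mathrm{Sp})$, the augmented cosimplicial object*
$$\mathbf K(R)\to\mathbf K(R\otimes MU^{\otimes\bullet+1})$$
*has exponent $\le m$ in $\operatorname{Fun}(I,\mathrm{Sp})$.*

*Proof.* The map $\tau_{\ge0}R\to R$ is a $T(n)\oplus T(n+1)$-equivalence, and it remains one after tensoring with powers of $MU$. By (Q1) we may assume that $R$ is connective and replace $\mathbf K$ by $L_{K(n+1)}\mathrm{TC}$.

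Consider the augmented cosimplicial diagram of connective cyclotomic spectra
$$X^k=\mathrm{THH}(R\otimes MU^{\otimes k+1})=\mathrm{THH}(R)\otimes\mathrm{THH}(MU)^{\otimes k+1},\qquad k\ge-1 .$$
Let $\mathcal I$ be the class of spectra $Z$ such that $L_{K(n+1)}(Z\otimes\mathrm{TC}(X^\bullet))$ has finite exponent, bounded independently of $I$ and $R$. By Lemma 2.1(1), $\mathcal I$ is a thick tensor ideal. We must show that $L_{n+1}\mathbb S\in\mathcal I$. By (Q3a) it suffices to show that $MU\in\mathcal I$.

Cyclotomic spectra are tensored over spectra, so we may form $MU\otimes X^\bullet$. The circle acts trivially on the new factor $MU$. By (Q2), the natural map
$$MU\otimes\mathrm{TC}(X^\bullet)\to\mathrm{TC}(MU\otimes X^\bullet)$$
is a $p$-adic equivalence.

As a diagram of spectra with $S^1$-action, $MU\otimes X^\bullet$ is $\mathrm{THH}(R)$ tensored with the Amitsur complex of the map
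$$MU\to MU\otimes\mathrm{THH}(MU)$$
in $\operatorname{CAlg}(\mathrm{Sp}^{BS^1})$. This map has a retraction in the same category:
$$MU\otimes\mathrm{THH}(MU)\to MU\otimes MU\to MU.$$
The first arrow comes from the equivariant map $S^1\to *$, and the second is multiplication. Hence $MU\otimes X^\bullet$ is split in $\operatorname{Fun}(I,\mathrm{Sp}^{BS^1})$.

The splitting need not respect the cyclotomic Frobenius. It does, however, split each of the last two terms of the fiber sequence in (Q2). By Lemma 2.1, $\mathrm{TC}(MU\otimes X^\bullet)$ has exponent $\le2$. Thus $MU\in\mathcal I$. ∎

**Proof of Theorem C.** Let $R\to R'$ be a $K(n)\oplus K(n+1)$-equivalence. By (Q3b), the map $R\otimes MU^{\otimes k+1}\to R'\otimes MU^{\otimes k+1}$ is a $T(n)\oplus T(n+1)$-equivalence for each $k\ge0$. By (Q1) it induces an equivalence on $\mathbf K$. Totalize and apply Proposition 3.1. ∎

## 4. Elements of trace one

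Let $G$ be a finite group, and write $\operatorname{tr}(x)=\sum_{g\in G}gx$.

**Lemma 4.1.** *Let $C$ be a commutative ring with $G$-action. Suppose that $\operatorname{tr}(x)$ is a unit for some $x\in\pi_0C$. Then every $C$-module $M$ in $\mathrm{Sp}^{BG}$ is $0$-nilpotent.*

*Proof.* Multiplication by $x$ is a non-equivariant self-map of $M$. Consider the equivariant composite
$$M\to\operatorname{Ind}_1^GM\xrightarrow{\operatorname{Ind}(x)}\operatorname{Ind}_1^GM\to M,$$
whose outer maps are the unit for coinduction and the counit for induction. On homotopy groups it sends $y$ to $\sum_g g(x\cdot g^{-1}y)=\operatorname{tr}(x)y$. It is therefore an equivalence. ∎

The next result is a variant of [CM, Corollary 5.21], which treats étale covers.

**Proposition 4.2.** *Let $C$ be a commutative ring with $G$-action. If $\operatorname{tr}(x)=1$ for some $x\in\pi_0C$, then $\mathbf K^f(C)$ and $\mathbf K(C)$ are $3$-nilpotent.*

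*Proof.* By (Q1) we may assume that $C$ is connective, and it suffices to show that $\mathrm{TC}(C)$ is $3$-nilpotent. Put $T=\mathrm{THH}(C)^\wedge_p$ and fix $k\ge1$.

The inclusion $C_{p^k}\subset S^1$ gives a $C_{p^k}$-equivariant map $C^{\otimes p^k}\to T$. Composing with the equivariant map $x^{\otimes p^k}\colon\mathbb S\to C^{\otimes p^k}$ gives a class $y\in\pi_0T^{hC_{p^k}}$ that lifts $x^{p^k}\in\pi_0T$. The image of $\operatorname{tr}(y)$ in $\pi_0T$ is
$$\sum_g(gx)^{p^k}\equiv\Big(\sum_g gx\Big)^{p^k}=1\pmod p.$$
This is a unit because $T$ is $p$-complete. Multiplication by $\operatorname{tr}(y)$ is then a $C_{p^k}$-equivariant self-equivalence of $T$, so $\operatorname{tr}(y)$ is a unit in $\pi_0T^{hC_{p^k}}$.

By Lemma 4.1, both $T^{hC_{p^k}}$ and its module $(T^{tC_p})^{h(C_{p^k}/C_p)}$ are $0$-nilpotent for $G$. Since $T$ and $T^{tC_p}$ are $p$-complete, the limits of these spectra over $k$ are $T^{hS^1}$ and $(T^{tC_p})^{h(S^1/C_p)}$. A sequential limit is the fiber of a map between products, so both limits are $1$-nilpotent. By (Q2), $\mathrm{TC}(C)$ is $3$-nilpotent. ∎

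## 5. Finite Galois descent

We prove Theorem E. Put $R'=L_{T(n)}(R\otimes_AB)$ and $\mathcal D=\operatorname{Perf}(R')$. Write $\widehat{\operatorname{Mod}}$ for $T(n)$-local modules.

By (Q3c) and [Ro, Proposition 6.3.3], $B$ is faithful over $A$. Hence
$$\widehat{\operatorname{Mod}}(R)\simeq\widehat{\operatorname{Mod}}(R')^{hG}.$$
Faithfulness also shows that $B^{hH}\to B$ is $H$-Galois for $H\subset G$, and that $A\to B^{hH}$ is $G/H$-Galois when $H$ is normal [Ro, Theorem 7.2.3].

For any ring $r$ with $G$-action, let $f^*\colon\operatorname{Mod}(r)^{hG}\to\operatorname{Mod}(r)$ be the forgetful functor. It has a two-sided adjoint $f_*$, and $f^*f_*=\bigoplus_{g\in G}g$. The twisted group ring $r\rtimes G$ is the endomorphism ring of $f_*r$. Its underlying spectrum is $\bigoplus_Gr$. We obtain full subcategories of $\widehat{\operatorname{Mod}}(R)$,
$$\operatorname{Perf}(R)\subset\mathcal D^{hG}\supset\operatorname{Perf}(R'\rtimes G).$$

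**Lemma 5.1** (compare [CMNN2, §4]). *Both inclusions induce equivalences on $\mathbf K^f$.*

*Proof.* Let $F$ be a finite spectrum of type $n$, and let $\mathcal M$ be the category of compact objects of $\widehat{\operatorname{Mod}}(R)$. As a thick subcategory, $\mathcal M$ is generated by $F\otimes R$. It is also generated by $f_*(F\otimes R')$, because $f^*$ is conservative and preserves colimits. So $\mathcal M$ lies in all three categories.

For $M\in\mathcal D^{hG}$ we have
$$\operatorname{map}_R(F\otimes M,-)\simeq DF\otimes\operatorname{map}_{R'}(f^*M,f^*(-))^{hG}.$$
This functor preserves colimits by (Q3c) and (Q3d), since $f^*M$ is perfect. Thus $F\otimes M\in\mathcal M$.

The Verdier quotient of each of the three categories by $\mathcal M$ is therefore killed by $F$. Its mapping spectra are then $L^f_{n-1}$-local, and (Q4a) applies. ∎

**Proposition 5.2.** *Suppose that $G$ has prime order $\ell\ne p$. Then $\mathbf K^f(B)_{hG}\to\mathbf K^f(B\rtimes G)$ is an equivalence.*

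The proof is modeled on Thomason's concentration theorem [Th92]: the cofiber depends only on the fixed locus of the action.

*Proof.* Let $b=\tau_{\ge0}B$. Let $c$ be the colimit of $b\colon BG\to\operatorname{CAlg}(\mathrm{Sp}_{(p)})$. Then $c$ is connective, and $b\to c$ is equivariant for the trivial action on $c$.

*Step 1: $c$ is $T(n)\oplus T(n+1)$-acyclic.* It is $T(n+1)$-acyclic because it is a $b$-algebra.

Put $C=L_{T(n)}c$. We have an equivariant map $h\colon B\to C$. Since $\ell$ is invertible, $C^{BG}\simeq C$. So the equivariant composite $A\to C$ is a map of commutative rings with its trivial equivariant structure. Hence $h$ is an equivariant map of $A$-algebras to an $A$-algebra with trivial action. In particular $hg\simeq h$ as $A$-algebra maps, for every $g\in G$.

The Galois condition gives $L_{T(n)}(C\otimes_AB)\simeq\prod_GC$, and the maps $hg$ induce the different projections to $C$. These projections are homotopic, which forces $C=0$.

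*Step 2: twisted THH.* Let $g\neq1$ in $G$. For a commutative ring $r$ with $G$-action, let $r_g$ be the bimodule $r$ twisted on one side by $g$. Then $\mathrm{THH}(r;r_g)=r\otimes_{r\otimes r}r_g$ is the colimit $r_{h\mathbb Z}$ in commutative rings, where $\mathbb Z$ acts through $g$. We claim that $b_{h\mathbb Z}\to c_{h\mathbb Z}$ is an equivalence.

Both sides preserve colimits as functors of $b\in\operatorname{Fun}(BG,\operatorname{CAlg}(\mathrm{Sp}_{(p)}))$. This category is generated under colimits by the algebras $\operatorname{Sym}(\bigoplus_GY)$, for $Y$ a $p$-local spectrum. For such an algebra, $c=\operatorname{Sym}(Y)$. Since $g$ generates $G$, the map in question is $\operatorname{Sym}$ applied to the map
$$Y\otimes S^1_+\to Y\otimes S^1_+$$
induced by the $\ell$-fold cover of the circle. That map is a $p$-local equivalence, which proves the claim.

*Step 3.* Let $Q(r)$ be the cofiber of the map of cyclotomic spectra $\mathrm{THH}(r)_{hG}\to\mathrm{THH}(r\rtimes G)$. There is the usual decomposition by conjugacy classes, natural in $r$:
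$$\mathrm{THH}(r\rtimes G)\simeq\bigoplus_{g\in G}\mathrm{THH}(r;r_g)_{hG}.$$
To obtain it, take categorical traces in $\mathrm{id}\simeq(f_*f^*)_{hG}$ and use that $f_*f^*$ and $f^*f_*=\bigoplus_gg$ have the same trace. The action preserves the summands because $G$ is abelian. The map from $\mathrm{THH}(r)_{hG}$ is the inclusion of the summand $g=1$.

By Step 2, $Q(b)\to Q(c)$ is an equivalence of underlying spectra, hence of cyclotomic spectra. By (Q1) and (Q2), for $r=b$ and $r=c$,
$$L_{T(n+1)}\mathrm{TC}(Q(r))\simeq\operatorname{cofib}\big(\mathbf K^f(r)_{hG}\to\mathbf K^f(r\rtimes G)\big).$$
For $r=c$ both terms on the right vanish, by Step 1 and (Q1). So the cofiber vanishes for $r=b$. By (Q1) we may replace $b$ by $B$. ∎

**Proof of Theorem E.** First let $G$ have prime order $\ell\ne p$. By Proposition 5.2 and Lemma 5.1 for $R=A$, the unit of $\pi_0\mathbf K^f(\operatorname{Perf}(B)^{hG})$ equals $f_*x$ for some $x\in\pi_0\mathbf K^f(B)$.

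For $y\in\pi_*\mathbf K^f(\mathcal D^{hG})$, the projection formula gives $y=f_*(x\cdot f^*y)$. So $f^*$ is injective. Its image consists of all the invariants, because $f^*f_*=\sum_gg$ and $\ell$ is invertible. With Lemma 5.1 this gives
$$\pi_*\mathbf K^f(R)\cong(\pi_*\mathbf K^f(R'))^G,$$
which is the theorem in this case.

By induction through intermediate extensions, the theorem holds for cyclic groups of order prime to $p$.

Now let $G$ be arbitrary. We have shown that $\mathbf K^f(\mathcal D^{hH})\to\mathbf K^f(\mathcal D)^{hH}$ is an equivalence for each cyclic $H\subset G$ of order prime to $p$. Take the limit over these orbits. On the left we get $\mathbf K^f(\mathcal D^{hG})\simeq\mathbf K^f(R)$, by (Q4b) and Lemma 5.1. On the right we get $\mathbf K^f(\mathcal D)^{hG}$, since this family of subgroups contains the trivial one.

The statement for $\mathbf K$ follows by $K(n+1)$-localization, using (Q3c). ∎

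## 6. Proof of Theorem A

The following is the Clausen–Mathew criterion, in the form we need.

**Lemma 6.1.** *Let $G$ be profinite and $\mathcal F$ a sheaf of $T(n+1)$-local spectra on finite continuous $G$-sets. Suppose that the $U/N$-action on $\mathcal F(G/N)$ is $d$-nilpotent for all open $N\trianglelefteq U$. Then $\mathcal F$ is Postnikov complete and $\mathcal F(*)\simeq\mathcal F(G)^{hG}$. There is a strongly convergent spectral sequence*
$$H^s_c(G;\pi_t(V\otimes\mathcal F(G)))\Rightarrow\pi_{t-s}(V\otimes\mathcal F(*))$$
*with $E^{s,t}_{d+2}=0$ for $s>d$.*

*Proof.* Postnikov completeness is [CM, Proposition 4.9].

For $N$ open and normal in $G$, the diagram $\mathcal F(*)\to\mathcal F((G/N)^{\bullet+1})$ is the cobar complex of $\mathcal F(G/N)$. So it has exponent $\le d+1$. Tensor with $V$ and take the filtered colimit over $N$. By (Q3d) the result is
$$V\otimes\mathcal F(*)\to V\otimes\mathcal F(G^{\bullet+1}).$$
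For this diagram the maps $F_{k+d+1}\to F_k$ are filtered colimits of null maps, so they vanish on homotopy groups. It is therefore a limit diagram, and its Bousfield–Kan spectral sequence converges strongly with the stated vanishing line.

The homotopy groups of $V\otimes\mathcal F(G^{\bullet+1})$ form the complex of continuous cochains of the discrete $G$-module $\pi_*(V\otimes\mathcal F(G))$. This identifies the $E_2$-term. Finally, $V\otimes-$ is conservative and commutes with totalization, so $\mathcal F(*)\simeq\mathcal F(G)^{hG}$. ∎

**Lemma 6.2.** *There is a map of spectra $\bar E\to L_{K(n)}MU$ that sends $1$ to $1$.*

*Proof.* Hovey and Sadofsky [HS], extending work of Baker and Würgler, show that $L_{K(n)}BP$ is the $K(n)$-localization of a sum of suspensions of the Johnson–Wilson spectrum $E(n)$. By Quillen's splitting, the same holds for $L_{K(n)}MU$.

The spectrum $\bar E$ is $K(n)$-locally free over $E(n)$, so it has $L_{K(n)}E(n)$ as a retract. Thus $L_{K(n)}MU$ is a retract of an $\bar E$-module $M$. Extend the image of $1$ in $\pi_0M$ to a module map $\bar E\to M$, and compose with the retraction. ∎

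**Proof of Theorem A.** Put $R_U=R\hat\otimes_AB_U$ and $\mathcal F(G/U)=\mathbf K(R_U)$. By Theorem E, $\mathcal F(G/U)\simeq\mathcal F(G/N)^{h(U/N)}$ for all open $N\trianglelefteq U$. So $\mathcal F$ is a sheaf.

The map $\operatorname{colim}R_U\to R\hat\otimes_AB$ is a $T(n)$-equivalence between $T(n+1)$-acyclic rings. K-theory preserves filtered colimits, so (Q1) identifies the stalk with $\mathbf K(R\hat\otimes_AB)$. These two observations hold equally for $\mathbf K^f$.

It remains to verify the hypothesis of Lemma 6.1. Fix $N\trianglelefteq U$ and put $H=U/N$. The map of Lemma 6.2 induces an $H$-equivariant map
$$\bar E\hat\otimes B_N\to MU\hat\otimes B_N$$
that preserves the unit. It therefore sends an element of trace one to an element of trace one. It follows that each commutative ring $L_{K(n)}(B_N\otimes MU^{\otimes k+1})$, for $k\ge0$, has an element of trace one. By Theorem C and Proposition 4.2,
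$$\mathbf K(B_N\otimes MU^{\otimes k+1})\simeq\mathbf K\big(L_{K(n)}(B_N\otimes MU^{\otimes k+1})\big)$$
is $3$-nilpotent for $H$.

Apply Proposition 3.1 with $I=BH$. It shows that $\mathbf K(B_N)$ is an $H$-equivariant retract of
$$\operatorname{Tot}_{m-1}\mathbf K(B_N\otimes MU^{\otimes\bullet+1}).$$
This partial totalization has a filtration with $m$ layers. Each layer is a shift of a retract of one of the cosimplicial terms, so it is $3$-nilpotent. Hence $\mathbf K(B_N)$ is $(4m-1)$-nilpotent, and so is its module $\mathbf K(R_N)$. Lemma 6.1 now applies with $d=4m-1$. ∎

## 7. Proof of Theorem B

Let $P$ be the $\mathbb E_3$-$MU$-algebra form of $BP\langle n\rangle$ constructed by Hahn and Wilson [HW]. Let $\Gamma$ be the height $n$ formal group over $\mathbb F_p$ obtained from $P$ by setting $v_n=1$ and $v_i=0$ for $i<n$. We quote two results.

**(Q5)** [AK, Theorem A]. The map $L^f_{n+1}\mathrm K(P)\to L_{n+1}\mathrm K(P)$ is an equivalence.

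**(Q6)** [ABM, §8]. For each finite field $k$ of characteristic $p$, adjoining a root of $v_n$ and extending coefficients gives an $\mathbb E_1$-$P$-algebra $e_k$ with
$$\pi_*e_k=W(k)[v_1,\dots,v_{n-1},u],\qquad |u|=2,\quad u^{p^n-1}=v_n.$$
As a ring, $L_{K(n)}e_k$ is the Lubin–Tate theory $E(k,\Gamma)$.

This way of transferring information from $P$ to Lubin–Tate theory is used in [ABM] and [BM]. By (Q1) and (Q3b), $\mathbf K^f(e_k)\simeq\mathbf K^f(E(k,\Gamma))$. This spectrum is a module over $L_{n+1}^f\mathrm K(P)$. So (Q5) and (Q3a) give
$$\mathbf K^f(e_k)\simeq\mathbf K^f(E(k,\Gamma))\simeq\mathbf K(E(k,\Gamma)).\tag{7.1}$$
There is a map of commutative rings $E(k,\Gamma)\to\bar E$. By (Q3a), $\mathbf K^f(\bar E)$ is also $K(n+1)$-local.

**Lemma 7.1.** *Let $\mathbb S_{K(n)}\to B$ be a potentially tame $G$-Galois tower such that $\mathbf K^f(B)$ is $K(n+1)$-local. Then for every $K(n)$-local ring $R$, the map $\mathbf K^f(R)\to\mathbf K^f(R\hat\otimes B)^{hG}$ is $K(n+1)$-localization.*

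*Proof.* The spectrum $\mathbf K^f(R\hat\otimes B)$ is a $\mathbf K^f(B)$-module, so it is $K(n+1)$-local. Hence the map of sheaves $\mathbf K^f(R\hat\otimes B_U)\to\mathbf K(R\hat\otimes B_U)$ is an equivalence on stalks.

The value of a sheaf on $G^{s+1}$ is a filtered colimit of finite products of copies of its stalk. So this map is an equivalence on continuous homotopy fixed points. By Theorem A, the fixed points of the target are $\mathbf K(R)$. ∎

**Proof of Theorem B.** We begin with (2). Let $A$ be a complex orientable $K(n)$-local commutative ring. Lemma 6.2 and a complex orientation give a unit-preserving map of spectra $\bar E\to A$. So $A\hat\otimes\bar E^{hN}$ has an element of trace one for all open $N\trianglelefteq U$ in $\bar{\mathbb G}$.

By Theorem E and Proposition 4.2, Lemma 6.1 applies with $d=3$ to the sheaf $\bar{\mathbb G}/U\mapsto\mathbf K^f(A\hat\otimes\bar E^{hU})$. Thus
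$$\mathbf K^f(A)\simeq\mathbf K^f(A\hat\otimes\bar E)^{h\bar{\mathbb G}}.$$
The right side is $K(n+1)$-local by Lemma 7.1. By (Q3a), so is $\mathbf K^f(R)$ for every $A$-algebra $R$. This proves (2).

In particular $\mathbf K^f(E_n)$ is $K(n+1)$-local. Part (1) now follows from Lemma 7.1. ∎

## 8. Proof of Theorem D

We first prove finiteness for Lubin–Tate theories. Say that a cyclotomic spectrum $X$ *satisfies the Segal conjecture* if its Frobenius $\varphi\colon X\to X^{tC_p}$ has bounded above cofiber. Say that it is *Tate nilpotent* if $X^{tC_p}$ lies in the thick tensor ideal of $\mathrm{Sp}^{BS^1}$ generated by $DS^1_+$.

**(Q7)** [HW, §3.3, especially Theorem 3.3.2]. Let $X$ be a bounded below, $p$-power torsion cyclotomic spectrum.

* (a) If $\mathrm{TR}(X)$ is bounded, then $X$ is Tate nilpotent.
* (b) If $X$ is Tate nilpotent and satisfies the Segal conjecture, then $\mathrm{TR}(X)$ is bounded.
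* (c) $F\otimes\mathrm{TR}(P)$ is bounded for every finite spectrum $F$ of type $n+2$.

Fix a finite field $k$. Write $e=e_k$ and $W=W(k)$.

**Lemma 8.1.** *$V\otimes\mathrm{THH}(e)$ satisfies the Segal conjecture.*

*Proof.* We adapt the method of [HW, §4]. All spectra in this proof are $p$-completed, weight by weight in the graded case.

The Whitehead filtration $\tau_{\ge*}e$ is an algebra over $\tau_{\ge*}P$. It induces a filtration $\mathrm{Fil}^*$ of $\mathrm{THH}(e)$ in which $\mathrm{Fil}^j$ is $j$-connective. The Frobenius refines to a map
$$\mathrm{Fil}^j\to(\mathrm{Fil}^{pj})^{tC_p}$$
of filtered $\tau_{\ge*}P$-modules, compatible with the Frobenius on associated graded objects [AMMN, Appendix A]. Both filtrations are complete, by the connectivity bound. Let $Q$ be the filtered cofiber.

Put $\Lambda=\operatorname{gr}e$ and $\Lambda'=\operatorname{gr}P$. In weight $j$ they are concentrated in degree $j$, so their multiplicative structures are determined by their homotopy rings. In particular, $\Lambda$ is canonically a commutative $\Lambda'$-algebra. The associated graded of $\mathrm{Fil}^*$ is $\mathrm{THH}(\Lambda)$.

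As an associative $W$-algebra, $\Lambda\simeq W\otimes\Sigma^\infty\Pi$. Here $\Pi$ is the smash product of the free pointed monoids on spheres of dimensions $|v_1|,\dots,|v_{n-1}|,|u|$. The weight $j$ part of $\mathrm{THH}(\Lambda)$ is therefore $\mathrm{THH}(W)\otimes Y_j$, where $Y_j$ is the weight $j$ part of the cyclic bar construction of $\Pi$.

Each $Y_j$ is a finite $C_p$-complex. Its fixed subspace is $Y_{j/p}$, understood to be a point if $p\nmid j$. The Frobenius is induced by the inclusion of this subspace [HM]. Finite free $C_p$-complexes contribute nothing to the Tate construction, so
$$(\mathrm{THH}(W)\otimes Y_j)^{tC_p}\simeq\mathrm{THH}(W)^{tC_p}\otimes Y_{j/p}.$$
It follows that, as $\mathrm{THH}(\Lambda)$-modules,
$$\operatorname{gr}Q\simeq Q_W\otimes_{\mathrm{THH}(W)}\mathrm{THH}(\Lambda),$$
where $Q_W$ is the cofiber of the Frobenius of $\mathrm{THH}(W)$. The spectrum $Q_W$ is bounded above, by Bökstedt–Madsen and Rognes; see also [Ma, Corollary 5.3].

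Now $\mathbb F_p\otimes_{\Lambda'}\mathrm{THH}(\Lambda)$ is a perfect $\mathrm{THH}(W)$-module. Indeed, it is connective, and its base change to $W$ has finite total homotopy, namely
$$\pi_*e/(p,v_1,\dots,v_n)\otimes{\textstyle\bigwedge}(dv_1,\dots,dv_{n-1},du).$$
So $\mathbb F_p\otimes_{\Lambda'}\operatorname{gr}Q$ is bounded above, uniformly in the weight.

The Koszul construction makes $\mathbb F_p$ a finite filtered $\tau_{\ge*}P$-module. Tensoring with it preserves completeness, so $\mathbb F_p\otimes_PQ$ is bounded above. Finally, $V\otimes P$ has finite total homotopy, so it lies in the thick subcategory of $P$-modules generated by $\mathbb F_p$. Hence $V\otimes Q$ is bounded above. ∎

**Proposition 8.2.** *The group $\pi_t(V\otimes\mathbf K(E(k,\Gamma)))$ is finite for every $t$.*

*Proof.* Let $F$ be the endomorphism ring of a finite spectrum of type $n+2$. By (Q7a) and (Q7c), $F\otimes\mathrm{THH}(P)$ is Tate nilpotent. So is its module $F\otimes\mathrm{THH}(e)$. This module satisfies the Segal conjecture by Lemma 8.1 and the thick subcategory theorem. By (Q7b), $F\otimes\mathrm{TR}(e)$ is bounded; compare [Mao]. Hence $F\otimes\mathrm{TC}(e)$ is bounded.

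Let $v$ be a $v_{n+1}$-self map of $V$. Its cofiber has type $n+2$, so $v$ acts by isomorphisms on $\pi_*(V\otimes\mathrm{TC}(e))$ in high degrees. By (Q1) and (7.1), inverting $v$ gives $\pi_*(V\otimes\mathbf K(E(k,\Gamma)))$. It remains to show that $\mathrm{TC}(e)/p$ has finite homotopy groups.

The connective cyclotomic spectrum $X=\mathrm{THH}(e)/p$ has finite homotopy groups. So for a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$, the diagonal
$$X\to\operatorname*{colim}_{S\in\mathcal U}\prod_SX$$
is an equivalence. Here products of connective cyclotomic spectra are computed on underlying spectra. The functor $\mathrm{TC}$ preserves products, and it preserves this colimit by (Q2). Thus the diagonal map from $\pi_t\mathrm{TC}(X)$ to its ultrapower is bijective. This forces $\pi_t\mathrm{TC}(X)$ to be finite. ∎

**Proof of Theorem D.** It suffices to treat $\bar E^{hU}$ for $U$ open in $\bar{\mathbb G}$. Put $M=\pi_t(V\otimes\mathbf K(\bar E))$. It is a discrete $\bar{\mathbb G}$-module, killed by a power of $p$. By the vanishing line in Theorem A, it suffices to show that each $H^s_c(U;M)$ is finite.

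Identify $\bar E$ with $E(\overline{\mathbb F}_p,\Gamma)$. For each finite field $k$, this makes $H_k=\operatorname{Gal}(\overline{\mathbb F}_p/k)$ a closed subgroup of $\bar{\mathbb G}$. Apply Theorem A to the étale $H_k$-Galois tower $E(k,\Gamma)\to\bar E$. Since $H_k$ has cohomological dimension one, $M^{H_k}$ is a quotient of $\pi_t(V\otimes\mathbf K(E(k,\Gamma)))$. It is finite by Proposition 8.2. Every open subgroup of $\bar{\mathbb G}$ contains some $H_k$, so $M$ has finite invariants under every open subgroup.

The group $\bar{\mathbb G}$ has an open subgroup that is the product of a compact $p$-adic Lie group and $\widehat{\mathbb Z}$. Hence $U$ has an open normal subgroup $J\times Z$, where $J$ is a $p$-adic analytic pro-$p$ group and $Z$ has order prime to $p$.

The Pontryagin dual of $M^Z$ is a compact $\mathbb Z_p[[J]]$-module with finite coinvariants. It is finitely generated by Nakayama's lemma. The ring $\mathbb Z_p[[J]]$ is noetherian, by Lazard's theorem, so the homology groups of this module are finitely generated over $\mathbb Z_p$. They are killed by a power of $p$, hence finite. Dually,
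$$H^s_c(J\times Z;M)=H^s_c(J;M^Z)$$
is finite for every $s$. The Hochschild–Serre spectral sequence for $J\times Z\trianglelefteq U$ now shows that $H^s_c(U;M)$ is finite. ∎
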